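\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\R\mathrm{P}}
\newcommand{\CZ}{\mu_{\mathrm{CZ}}}
\newcommand{\hmu}{\widehat{\mu}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}

\begin{document}
\title{On the number of leaf-wise intersections in the Ekeland-Hofer theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Ekeland-Hofer, a centrally symmetric Hamiltonian perturbation has a pair of leaf-wise intersection points on every centrally symmetric, star-shaped hypersurface in $\R^{2n}$. Albers-Frauenfelder obtain infinitely many, unless one of them lies on a closed characteristic. We determine the least possible number of pairs. For every $n\geq2$ it is one for star-shaped, two for convex, and three for strictly convex hypersurfaces. In particular, Sandon's conjecture on translated points, which predicts $2n$, fails on $\RP^{2n-1}$, even for the contact form of an ellipsoid. The l\kern0ptower bounds come from a sharp inequality for the mean indices of the closed characteristics which carry the leaf-wise intersection points.
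\end{abstract}
\maketitle

\section{Introduction}

Let $S\subset\R^{2n}$ be a compact, connected, smooth hypersurface and denote by $L_S(x)$ the characteristic through $x\in S$ with respect to the standard symplectic form $\om$. Following Moser \cite{Mo}, a \emph{leaf-wise intersection point} of a symplectomorphism $\psi$ is a point $x\in S$ with
\begin{equation}
\psi(x)\in L_S(x)\;.
\end{equation}
We say that $S$ is \emph{$\Z/2$-invariant} if $S=-S$, and that $\psi$ is \emph{admissible} if it is isotopic to the identity through symplectomorphisms of $\R^{2n}$ commuting with $x\mapsto-x$. In this situation leaf-wise intersection points come in pairs $\pm x$. Star-shaped always means transverse to the radial vector field.

\begin{Thm}[\cite{EH89}, \cite{AF}]\label{thm:old}
Let $S$ be $\Z/2$-invariant and let $\psi$ be admissible. If $S$ is of restricted contact type, then $\psi$ has a leaf-wise intersection point. If $S$ is star-shaped and there are only finitely many such points, then one of them lies on a closed characteristic.
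\end{Thm}

The first assertion is due to Ekeland-Hofer and the second to Albers-Frauenfelder. For $n\geq2$ and generic $\psi$ the second yields infinitely many leaf-wise intersection points, see \cite{AF}. For a given $\psi$, however, neither guarantees more than one pair.

The expected number comes from contact geometry. A star-shaped, $\Z/2$-invariant $S$ is the same as a contact form for the standard contact structure on $\RP^{2n-1}=S/\pm$. We call $\psi$ \emph{homogeneous} if it is the time-one map of a time-dependent Hamiltonian on $\R^{2n}\setminus\{0\}$ which is even and homogeneous of degree two. These maps form a group containing $\mathrm{Sp}(2n)$. They are the lifts of the contactomorphisms of $\RP^{2n-1}$ which are contact isotopic to the identity. Cutting off the Hamiltonian near the origin makes a homogeneous map admissible without changing it on $S$. A pair $\pm x\in S$ with
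\begin{equation}\label{eqn:translated}
\psi(x)\in L_S(x)\cup L_S(-x)
\end{equation}
is a \emph{translated point} of the contactomorphism.

In analogy with the Arnold conjecture, Sandon \cite{Sa} conjectured that such a contactomorphism of a closed contact manifold has at least as many translated points as a function must have critical points, and in the non-degenerate case at least as many as a Morse function. On $\RP^{2n-1}$ both numbers are $2n$. Building on work of Givental \cite{Gi}, Sandon proved this bound for the contact form of the round sphere, and Allais \cite{Al} extended it to the round forms on lens spaces. For Floer theoretic results we refer to \cite{AM,MN,CKZ}.

Cant \cite{Ca} showed that the conjecture fails on $S^{2n-1}$, which is not orderable and for which Rabinowitz Floer homology vanishes. In contrast, $\RP^{2n-1}$ is orderable, and the equivariant Rabinowitz Floer homology computed in \cite{AF} is non-zero in every degree. For an arbitrary contact form on $\RP^{2n-1}$ the best lower bound we are aware of is one, see Theorem \ref{thm:old} and \cite{GKPS}.

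Our main result gives the optimal bounds. They do not grow with the dimension. Strictly convex means that the second fundamental form is positive definite.

\begin{Thm}\label{thm:main}
Let $n\geq2$. The minimal number of pairs of leaf-wise intersection points of an admissible map on a $\Z/2$-invariant hypersurface $S\subset\R^{2n}$ equals
\begin{enumerate}
\item one, if $S$ ranges over the star-shaped hypersurfaces,
\item two, if $S$ ranges over the convex hypersurfaces,
\item three, if $S$ ranges over the strictly convex hypersurfaces.
\end{enumerate}
The minima are attained by homogeneous maps with exactly one, two, and three translated points, respectively. In (1) and (2) these are non-degenerate. In (3) one can take the ellipsoid $(2n-1)|z_1|^2+|z_2|^2+\cdots+|z_n|^2=2$.
\end{Thm}

\begin{Cor}
For every $n\geq2$ the standard contact structure on $\RP^{2n-1}$ has a contact form for which some contactomorphism, contact isotopic to the identity, has exactly one translated point, and this point is non-degenerate. Thus both versions of Sandon's conjecture fail on $\RP^{2n-1}$, and the single pair in Theorem \ref{thm:old} is optimal.
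\end{Cor}

The next theorem replaces the conjectured bound and holds for every contact form. If $L_S(x)$ is closed we denote by $\hmu(x)$ the mean Conley-Zehnder index of this closed characteristic, traversed once. On the round sphere $\hmu=2n$.

\begin{Thm}\label{thm:resonance}
Let $S$ be star-shaped and $\Z/2$-invariant, and let $\psi$ be admissible with finitely many leaf-wise intersection points. Let $\pm x_1,\ldots,\pm x_r$ be those which lie on closed characteristics of positive mean index. Then
\begin{equation}\label{eqn:resonance}
\frac{1}{\hmu(x_1)}+\cdots+\frac{1}{\hmu(x_r)}\geq1\;.
\end{equation}
In particular, $r\geq\min_j\hmu(x_j)$.
\end{Thm}

\begin{Rmk}
Since the sum cannot be empty, Theorem \ref{thm:resonance} contains the theorem of Albers-Frauenfelder. It also gives the bound $2n$ whenever all closed characteristics have mean index greater than $2n-1$, for instance on the round sphere. Equality holds in \eqref{eqn:resonance} for our examples in cases (1) and (2).
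\end{Rmk}

\begin{Rmk}
The proof of Theorem \ref{thm:resonance} combines Givental's minimax over projective spaces \cite{Gi} with the counting argument which Ekeland-Hofer \cite{EH87} used for closed characteristics. The examples rest on the observation that a point on a short closed characteristic solves \eqref{eqn:translated} for many flow times, and thus can carry many homology classes. In case (3) we use the classical method of bifurcation from a manifold of solutions, compare Weinstein \cite{We}.
\end{Rmk}

\section{Equivariant minimax values}

We identify $\R^{2n}=\C^n$, so that $\om(u,v)=\langle iu,v\rangle$, and set $\lambda_0=\tfrac12\sum x_jdy_j-y_jdx_j$ and $X_H=i\nabla H$. A star-shaped, $\Z/2$-invariant hypersurface is the level set $S=H^{-1}(1)$ of a unique positive, even, $2$-homogeneous function $H$. The flow $\varphi^t$ of $X_H$ preserves $\lambda_0$ and parametrizes the characteristics, and $\lambda_0(X_H)=H$.

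For $u\in S$ let $\CZ(u,t)$ be the Conley-Zehnder index of the path $d\varphi^\tau(u)$, $\tau\in[0,t]$, in $\mathrm{Sp}(2n)$. This is the Maslov index of the path of graphs relative to the diagonal \cite{RS93}. If $L_S(u)$ is closed with minimal period $T$, then
\begin{equation}\label{eqn:mean}
\CZ(u,t)=\hmu(u)\,t/T+O(1)\;.
\end{equation}

Let $\psi=\psi_1$ be admissible with isotopy $\psi_s$. We write $\psi_s^*\lambda_0-\lambda_0=dg_s$ with $g_s(0)=0$ and set $g:=g_1$. The functions $g_s$ are even.

\begin{Prop}\label{prop:minimax}
Assume that $\psi$ has finitely many leaf-wise intersection points on $S$. Then there is a constant $C$ with the following property. For every $M$ and all integers $j\in[C,M]$ there exist points $y_j\in S$ and pairwise distinct times $t_j>0$ such that, with $u_j:=\varphi^{g(y_j)}(y_j)$,
\begin{equation}
\psi(y_j)=\varphi^{t_j}(u_j)\quad\text{and}\quad|\CZ(u_j,t_j)-j|\leq C\;.
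\end{equation}
\end{Prop}

\begin{proof}
\emph{Step 1: A homogeneous boundary value problem.} In $(\R^{2n}\times\R^{2n},-\om\oplus\om)$ we consider
\begin{equation}
\Lambda_s:=\big\{\big(\varphi^{g_s(y)}(y),\psi_s(y)\big)\mid y\in S\big\}\;.
\end{equation}
The form $-\lambda_0\oplus\lambda_0$ pulls back to $-\lambda_0-dg_s+\psi_s^*\lambda_0=0$ on $S$. The first component lies in $S$ and the second is an embedding. Therefore radial projection turns $\Lambda_s$ into a $\Z/2$-invariant isotopy of embedded Legendrian submanifolds of $S^{4n-1}$. The cone over $\Lambda_0$ is the diagonal $\Delta$. By the isotopy extension theorem in $\RP^{4n-1}$ there is an even, $2$-homogeneous Hamiltonian $G_s$, $s\in[\tfrac12,1]$, whose flow maps the cone over $\Lambda_1$ to $\Delta$.

We choose a smooth, positive, even, $2$-homogeneous function $K$ on $\R^{4n}\setminus\{0\}$ with $K(u,v)=H(v)$ near $\{H(u)=H(v)\}$. Its flow maps $(u,u)$ to $(u,\varphi^t(u))$. We set
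\begin{equation}
F_t(s,\cdot):=\begin{cases}2tK&\text{for }0\leq s<\tfrac12\\ G_s&\text{for }\tfrac12\leq s\leq1\end{cases}
\end{equation}
and identify $(\R^{4n},-\om\oplus\om,\Delta)$ linearly with $(\C^d,\om,\R^d)$, where $d=2n$. For $F=F_t$ the lines of non-zero solutions of
\begin{equation}\label{eqn:bvp}
\dot z=i\nabla F(s,z),\qquad z(0),z(1)\in\R^d
\end{equation}
correspond bijectively to the pairs $\pm y\in S$ with $\psi(y)=\varphi^t(u)$, where $u=\varphi^{g(y)}(y)$. By assumption there are finitely many such lines for each $t$.

For a non-zero solution $z$ let $\mu(z)$ be the Maslov index, relative to $\R^d$, of the path obtained by applying the linearized flow to $\R^d$. The Hessian of $G_s$ is bounded. Hence
\begin{equation}\label{eqn:maslov}
|\mu(z)-\CZ(u,t)|\leq C_1
\end{equation}
with $C_1$ independent of $z$ and $t$.

\emph{Step 2: Finite dimensional reduction.} The operator $A=-i\frac{d}{ds}$ with the boundary condition in \eqref{eqn:bvp} is self-adjoint on $L^2([0,1],\C^d)$. Its eigenvalues are $\pi k$, $k\in\Z$, each of multiplicity $d$. We split the form domain of $A$ as $E_-\oplus E\oplus E_+$, corresponding to $k<-N$, $|k|\leq N$, and $k>N$.

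Let $F(s,z)$ be piecewise smooth in $s$, and even, $2$-homogeneous, and smooth in $z\neq0$, with Hessian bounded by $\pi N$. Then $\nabla F$ is globally Lipschitz in $z$, and the action functional
\begin{equation}
\mathcal{A}_F(z)=\tfrac12\langle Az,z\rangle-\int_0^1F(s,z)\,ds
\end{equation}
is uniformly concave along $E_-$ and uniformly convex along $E_+$. The saddle point reduction of Amann-Zehnder \cite{AZ} gives a $C^1$-function
\begin{equation}
f_F:E\longrightarrow\R,\qquad f_F(\xi):=\max_{\eta_-\in E_-}\,\min_{\eta_+\in E_+}\mathcal{A}_F(\xi+\eta_-+\eta_+)
\end{equation}
whose critical points correspond bijectively to the solutions of \eqref{eqn:bvp}. It is even and $2$-homogeneous, it depends continuously on $F$, and $F\leq F'$ implies $f_F\geq f_{F'}$.

The saddle point $\eta_-+\eta_+$ depends continuously on $\xi$ in the $H^1$-norm, and non-zero solutions avoid the origin. By the implicit function theorem $f_F$ is therefore smooth near each non-zero critical point. Its Hessian is the reduction of the quadratic form of $A-B$, where $B(s)$ is the Hessian of $F$ along the solution $z$. The nullity $\nu$ and the Morse index $m$ of the reduced form satisfy
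\begin{equation}\label{eqn:morse}
\nu\leq d,\qquad|m-dN-\mu(z)|\leq2d\;.
\end{equation}
Indeed, for $B=0$ we have $m=dN$ and $\nu=d$. Along the path $\theta B$, $\theta\in[0,1]$, the reduced forms have the same kernels and crossing forms as the operators $A-\theta B$, and the spectral flow of these is computed by the Maslov index \cite{RS95}. The same formula holds for the quadratic form $f_F$ of any quadratic Hamiltonian $F$.

\emph{Step 3: Minimax.} The restriction of $f_F$ to the unit sphere descends to a function $\bar f_F$ on the real projective space $P=P(E)$. For $0\leq k\leq\dim P$ we set
\begin{equation}
c_k(F):=\inf\big\{c\mid H_k(\{\bar f_F<c\};\Z/2)\to H_k(P;\Z/2)\text{ is non-zero}\big\}\;.
\end{equation}
These numbers are critical values, they are continuous in $F$, and $c_k\leq c_{k+1}$. By Euler's identity the critical points of $\bar f_F$ at level $0$ are exactly the lines of critical points of $f_F$. We use two classical facts.
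\begin{enumerate}
\item[(a)] If $c_k=c_{k+1}=0$, then there are infinitely many critical points at level $0$. This is the Lusternik-Schnirelmann theorem.
\item[(b)] If $c_k=0$, then some critical point at level $0$ satisfies $m\leq k\leq m+\nu$, see \cite{Vi}.
\end{enumerate}
For (b) smoothness near the critical points at level $0$ suffices. One perturbs $\bar f_F$ there to a Morse function, whose $k$-th minimax value is attained at a point of index $k$, and passes to the limit.

If $f_F$ is a quadratic form, then $c_k<0$ for $k<m$ and $c_k>0$ for $k\geq m+\nu$. We apply this to the Hamiltonians $\tfrac12b(s)|z|^2$, whose Maslov index differs from $\frac d\pi\int_0^1b$ by at most $d$. There are a constant $b_0$ and step functions $b_T$ with
\begin{equation}
F_0\leq\tfrac12b_0|z|^2,\qquad F_T\geq\tfrac12b_T(s)|z|^2,\qquad\lim_{T\to\infty}\int_0^1b_T\,ds=\infty\;.
\end{equation}
Given $M$ we choose first $T$ and then $N$ large. By \eqref{eqn:morse} and monotonicity
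\begin{equation}
c_{dN+j}(F_0)>0>c_{dN+j}(F_T)\qquad\forall j\in[C_2,M]\;,
\end{equation}
where $C_2$ depends only on $b_0$ and $d$. Thus $c_{dN+j}(F_{t_j})=0$ for some $t_j\in(0,T)$. By (a) and Step 1 the times $t_j$ are pairwise distinct. By (b), \eqref{eqn:morse}, and \eqref{eqn:maslov} some solution at time $t_j$ satisfies $|\CZ(u_j,t_j)-j|\leq C_1+3d$.
\end{proof}

\section{Proof of Theorem \ref{thm:resonance}}

We apply Proposition \ref{prop:minimax} and count the indices $j$ for which $\pm y_j$ is a given pair $\pm x$. All error terms are independent of $M$.

If $L_S(x)$ is not closed, then $x$ determines $t_j$, so there is at most one such $j$. If $L_S(x)$ is closed with minimal period $T$, then $t_j=\tau+l_jT$ with a fixed $\tau\in[0,T)$ and pairwise distinct integers $l_j\geq0$. By \eqref{eqn:mean}
\begin{equation}
j=l_j\,\hmu(x)+O(1)\;.
\end{equation}
Hence there are $O(1)$ such indices if $\hmu(x)\leq0$, and at most $M/\hmu(x)+O(1)$ if $\hmu(x)>0$. Summing over the finitely many pairs gives
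\begin{equation}
M\leq\sum_{k=1}^r\frac{M}{\hmu(x_k)}+O(1)\;.
\end{equation}
We divide by $M$ and let $M\to\infty$. \qed

\section{Proof of Theorem \ref{thm:main}}

\subsection{The lower bounds}
They follow from Theorem \ref{thm:resonance} and the next lemma.

\begin{Lemma}
Let $n\geq2$. Every closed characteristic satisfies $\hmu\geq2$ if $S$ is convex, and $\hmu>2$ if $S$ is strictly convex.
\end{Lemma}

\begin{proof}
The second statement is due to Ekeland-Hofer \cite{EH87}, see also \cite[Section I.7]{Ek}. For the first let $z$ be a $T$-periodic orbit, let $B(s)\geq0$ be the Hessian of $H$ at $z(s)$, and set $B_\eps:=B+\eps$. The mean index of the system $\dot y=iB_\eps y$ equals $\lim m_k/k$, where $m_k$ is the Morse index of Ekeland's form
\begin{equation}
q_k(u)=\int_0^{kT}\Big(\langle B_\eps^{-1}u,u\rangle-\Big\langle i\int_0^su,u\Big\rangle\Big)ds
\end{equation}
on functions of mean zero, see \cite[Chapter I]{Ek} and \cite[Chapter 15]{Lo}.

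By homogeneity $z$ and $\dot z$ are $T$-periodic solutions of $\dot y=iBy$. No non-trivial linear combination $y$ of them is constant, since $\dot z$ is periodic, non-zero, and of mean zero. Let $u=By=-i\dot y$ on one of the intervals $[lT,(l+1)T]$ and $u=0$ elsewhere. Then
\begin{equation}
q_k(u)=\int_0^T\big\langle(BB_\eps^{-1}B-B)y,y\big\rangle\,ds<0\;.
\end{equation}
Functions belonging to different intervals are $q_k$-orthogonal. Thus $m_k\geq2k$. The mean index is continuous, so the claim follows as $\eps\to0$.
\end{proof}

\subsection{Toric hypersurfaces}
It remains to construct the examples. For $a\in\Z^n$ we write
\begin{equation}
H_a(z)=\tfrac12\sum a_j|z_j|^2,\qquad\varphi_a^t(z)=(e^{ia_1t}z_1,\ldots,e^{ia_nt}z_n)\;,
\end{equation}
and we abbreviate $z'=(z_2,\ldots,z_n)$. The translated points of a homogeneous map $\psi$ on $S=H^{-1}(1)$ are given by the zeros of the two maps
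\begin{equation}
S\times\R\longrightarrow\C^n,\qquad(z,t)\mapsto\psi(z)-\sigma\varphi^t(z),\qquad\sigma=\pm1\;.
\end{equation}
A translated point is \emph{non-degenerate} if all corresponding zeros are transverse. In our examples all translated points lie on the closed characteristic $S\cap\C e_1$, which is $\Z/2$-invariant. They are therefore exactly the pairs of leaf-wise intersection points.

The following observation allows us to use weights $a_j\leq0$. We set
\begin{equation}
Z(\psi):=\{z\neq0\mid|\psi(z)_j|=|z_j|\;\;\forall j\}\;.
\end{equation}

\begin{Lemma}\label{lem:toric}
Assume that $H$ is invariant under the standard action of the torus $T^n$ and agrees with $H_a$ on an open, $T^n$-invariant cone containing $Z(\psi)$. Then the translated points of $\psi$ on $S=H^{-1}(1)$ are the solutions $z\in S$ of
\begin{equation}\label{eqn:linear}
\psi(z)=\sigma\varphi_a^t(z),\qquad t\in\R/2\pi\Z,\quad\sigma=\pm1\;,
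\end{equation}
and non-degeneracy can be checked on this equation.
\end{Lemma}

\begin{proof}
Both flows preserve all $|z_j|$. Hence the solutions of both equations lie in $Z(\psi)$, and on the invariant cone the two flows coincide.
\end{proof}

\subsection{One pair on a star-shaped hypersurface}
Let $a=(2,-1,0,\ldots,0)$. For $(z,w)\in\C^n\times\C^n$ we put
\begin{equation}
P:=\frac{w_1+\bar z_1}{\sqrt2},\qquad Q:=\frac{w_1-\bar z_1}{\sqrt2}\;.
\end{equation}
For $\eps\in\R$ let $L_\eps\subset\C^n\times\C^n$ be the real subspace given by
\begin{equation}\label{eqn:L}
P=p+i\eps r,\qquad Q=z_2,\qquad w_j=z_{j+1}\;\;(2\leq j<n),\qquad w_n=e^{i\pi/4}(r+i\eps p)
\end{equation}
with $p,r\in\R$. It is parametrized by $v=(p,r,z')\in\R^{2n}$, and we write its elements as $(z_\eps(v),w_\eps(v))$.

Denote by $\om_\zeta$ the area form of a complex coordinate $\zeta$. Then $\om_{w_1}-\om_{z_1}=\om_P+\om_Q$. Thus $-\om\oplus\om$ restricts on $L_\eps$ to
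\begin{equation}
\om_P+\om_{w_n}=\eps\,dp\wedge dr+\eps\,dr\wedge dp=0\;,
\end{equation}
that is, $L_\eps$ is Lagrangian. If $z=0$, then $Q=0$ and hence $P=0$, which for $\eps\neq0$ forces $v=0$. Therefore, for $\eps\neq0$ the space $L_\eps$ is the graph of a map $A_\eps\in\mathrm{Sp}(2n)$.

\begin{Lemma}\label{lem:linear}
\leavevmode
\begin{enumerate}
\item If $\eps\neq0$, then $H_a>0$ on $Z(A_\eps)$.
\item If $z\neq0$ and $(z,\sigma\varphi_a^t(z))\in L_0$, then $z\in\R e_1$ and $\sigma e^{2it}=1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $z\in Z(A_\eps)$ and $w=A_\eps z$. Then
\begin{equation}
2H_a(z)=|z_1|^2+|w_1|^2-|z_2|^2=|P|^2\;.
\end{equation}
If $P=0$, then $p=r=0$ and $w_n=0$. Since $|z_2|=\cdots=|z_n|=|w_n|$ on $Z(A_\eps)$ we get $v=0$, a contradiction. This proves (1).

For (2) let $w=\sigma\varphi_a^t(z)$. Choose $\kappa\in\{1,i\}$ with $\kappa^2=\sigma$ and set $\zeta:=\kappa e^{it}$ and $u:=\zeta z_1$. Then $w_1=\zeta u$ and $\bar z_1=\zeta\bar u$, so that
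\begin{equation}
P=\sqrt2\,\zeta\re u,\qquad z_2=Q=\sqrt2\,i\zeta\im u\;.
\end{equation}
For $2\leq j<n$ we have $w_{j+1}=\sigma z_{j+1}=\sigma w_j$. Hence
\begin{equation}
w_n=\pm w_2=\pm e^{-it}z_2=\pm\sqrt2\,i\kappa\im u\in\R\cup i\R\;.
\end{equation}
On $L_0$ we also have $w_n\in e^{i\pi/4}\R$. Thus $\im u=0$ and $z'=0$. Now $u$ is real and non-zero, and $P$ is real. This gives $\zeta=\pm1$ and $z_1\in\R$.
\end{proof}

We combine the two properties by a non-linear correction. For $v_0=(\sqrt2,0,0)$ we have
\begin{equation}
z_\eps(v_0)=e_1,\qquad w_\eps(v_0)=e_1+\eps b,\qquad b:=\sqrt2\,ie^{i\pi/4}e_n\;.
\end{equation}
The path $\eps\mapsto e_1+\eps b$ is a trajectory of the quadratic Hamiltonian $\re(z_1)\langle-ib,z\rangle$. We multiply this Hamiltonian by an even, $0$-homogeneous function which equals $1$ near $e_1$ and is supported in $\{H_a>0\}$. Let $\rho_\eps$ be the flow of the product at time $-\eps$. For small $\eps\neq0$ we define
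\begin{equation}
\psi:=\rho_\eps\circ A_\eps\;.
\end{equation}
This map is homogeneous and fixes $e_1$.

We claim that $H_a>0$ on $Z(\psi)$. Otherwise $H_a(\psi(z))=H_a(z)\leq0$ for some $z\in Z(\psi)$. Then $\rho_\eps$ fixes $\psi(z)$, so $\psi(z)=A_\eps z$, contradicting Lemma \ref{lem:linear}(1). By compactness $H_a\geq2\delta|z|^2$ on $Z(\psi)$ for some $\delta>0$. We choose a smooth function $\chi:\R\to(0,\infty)$ with $\chi(s)=s$ for $s\geq\delta$ and set
\begin{equation}
H(z):=|z|^2\chi\big(H_a(z)/|z|^2\big),\qquad S:=H^{-1}(1)\;.
\end{equation}
Then $S$ is star-shaped and $\Z/2$-invariant, and Lemma \ref{lem:toric} applies.

It remains to solve \eqref{eqn:linear}. Up to positive scaling its solutions are the zeros of
\begin{equation}
\mathcal{E}^\sigma_\eps(v,t):=\rho_\eps(w_\eps(v))-\sigma\varphi_a^t(z_\eps(v))
\end{equation}
on the compact manifold $\{|v|=\sqrt2\}\times\R/2\pi\Z$. This family of maps is smooth in $\eps$, also at $\eps=0$. The points $(\pm v_0,t)$ with $\sigma e^{2it}=1$ are zeros for all small $\eps$. By Lemma \ref{lem:linear}(2) there are no other zeros for $\eps=0$.

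We check that these zeros are transverse for $\eps=0$. Let $(\hat v,\hat t)$ lie in the kernel of the differential at $(v_0,t)$, and let $(\hat z,\hat w)\in L_0$ correspond to $\hat v$. Then
\begin{equation}
\hat w-\sigma\varphi_a^t(\hat z)=2i\hat t\,e_1\;.
\end{equation}
Both $L_0$ and the graph of $\sigma\varphi_a^t$ are Lagrangian and contain $(e_1,e_1)$. Hence $\om(e_1,\cdot)$ vanishes on the left-hand side, and $\hat t=0$. Lemma \ref{lem:linear}(2) now gives $\hat v\in\R v_0$. Since $\hat v$ is tangent to the sphere, $\hat v=0$.

By compactness and the implicit function theorem $\mathcal{E}_\eps^\sigma$ has no further zeros for small $\eps$, and all its zeros are transverse. Thus $\pm e_1$ is the only translated point of $\psi$, and it is non-degenerate. Its characteristic has period $\pi$ and mean index $a_1+a_2=1$.

\subsection{Two pairs on a convex hypersurface}
Let $a=(1,0,\ldots,0)$. We consider the linear symplectic map $A=D\oplus U$ of $\C\oplus\C^{n-1}$ given by
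\begin{equation}
D(x+iy)=2x+\tfrac i2y,\qquad U(z_2,\ldots,z_n)=(iz_n,z_2,\ldots,z_{n-1})\;.
\end{equation}
Since $U^{n-1}=i$, neither $1$ nor $-1$ is an eigenvalue of $U$. The unitary maps
\begin{equation}\label{eqn:rotation}
u\mapsto(u_1\cos\eps+u_2\sin\eps,\,-u_1\sin\eps+u_2\cos\eps,\,u_3,\ldots,u_n)
\end{equation}
form the flow of a quadratic Hamiltonian. We multiply it by an even, $0$-homogeneous function which equals $1$ for $|u_1|\leq\frac13|u|$ and $0$ for $|u_1|\geq\frac23|u|$. Let $\rho_\eps$ be the flow of the product, and set $\psi:=\rho_\eps\circ A$ for small $\eps>0$.

We claim that $z_1\neq0$ on $Z(\psi)$. Suppose that $z\in Z(\psi)$ and $z_1=0$. Then $u=Az$ satisfies $u_1=0$, so $\rho_\eps(u)$ is given by \eqref{eqn:rotation}. From $\psi(z)_1=0$ we get $z_n=0$ and $\psi(z)=Az$. Hence $|z_{j-1}|=|z_j|$ for $j\geq3$, and $z=0$, a contradiction.

By compactness $|z'|<R|z_1|$ on $Z(\psi)$ for some $R$. Let $S$ be the boundary of the convex body $\{|z_1|\leq\sqrt2,\;|z'|\leq2R\}$ after a small, convex, $T^n$-invariant rounding of its corner. Then $H=H_a$ on $\{|z'|<R|z_1|\}$, and Lemma \ref{lem:toric} applies.

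For $\eps=0$ equation \eqref{eqn:linear} reads
\begin{equation}\label{eqn:two}
Dz_1=\sigma e^{it}z_1,\qquad Uz'=\sigma z'\;.
\end{equation}
Its solutions satisfy $z'=0$. By compactness, for small $\eps$ all solutions of \eqref{eqn:linear} lie in the open cone $\{|(Az)_1|>\frac23|Az|\}$. There $\psi=A$, so they are again the solutions of \eqref{eqn:two}. These are given by $z'=0$ and $|Dz_1|=|z_1|$. The function $|De^{i\theta}|^2-1=\frac34(5\cos^2\theta-1)$ has four simple zeros on the circle, and $U-\sigma$ is invertible. Hence $\psi$ has exactly two translated points, and both are non-degenerate. Their characteristic has mean index $2$.

\subsection{Three pairs on an ellipsoid}
Let $q=2n-1$, $a=(q,1,\ldots,1)$, $H=H_a$, and $S=H^{-1}(1)$. All weights are odd, so $\varphi^\pi=-1$ and it suffices to treat $\sigma=1$. We start with a linear map whose translated points form several projective planes through a common line. Then we perturb it by the following function.

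\begin{Lemma}\label{lem:function}
There exists a Morse function $f$ on $\RP^2$ with exactly three critical points $p_0,p_1,p_2$, all of which lie on the line $\RP^1$, such that $f|_{\RP^1}$ has no other critical points, is non-degenerate at $p_0$ and $p_2$, and equals $f(p_1)+x^3$ in a local coordinate $x$ centered at $p_1$.
\end{Lemma}

\begin{proof}
The function $f([u:v:w])=uv/(u^2+v^2+w^2)$ has a minimum $p_0$, a saddle $p_1=[0:0:1]$, a maximum $p_2$, and no other critical points. We take a short arc of the parabola $[u:u^2:1]$ through $p_1$. Along it $f$ vanishes to order exactly three. We also take a short arc crossing the line $\{v=0\}$ transversely at $[1:0:0]$.

Each of the two arcs has one end in $\{f>0\}$ and one in $\{f<0\}$. Each of these sets is an open disk in which the level sets of $f$ are circles around the extremum. In each disk we prolong the two ends, disjointly and transversely to the level sets, so that they join smoothly at the extremum.

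We obtain an embedded circle on which $f$ has the required properties. It meets the line $\{u=0\}$ exactly once and transversely, so it is not contractible. Therefore a diffeomorphism of $\RP^2$ maps it to $\RP^1$.
\end{proof}

\emph{The linear map.} Choose $\lambda>1$ with $\lambda+\lambda^{-1}=2/\cos(\pi/q)$ and let $D(x+iy)=\lambda x+i\lambda^{-1}y$. We define
\begin{equation}
A(z):=\big(z_1,e^{i\tau_2}Dz_2,\ldots,e^{i\tau_n}Dz_n\big),\qquad\tau_j:=(4j-7)\pi/q\;.
\end{equation}
The map $e^{i(\tau_j-t)}D\in\mathrm{Sp}(2)$ has trace $(\lambda+\lambda^{-1})\cos(\tau_j-t)$ and is never the identity. Thus it has a fixed line if $t=\tau_j\pm\pi/q$ modulo $2\pi$, and no non-zero fixed vector otherwise. Consequently $\varphi^{-t}A$ has non-zero fixed vectors exactly at the times $t_m=2\pi m/q$, $m=0,\ldots,q-1$. Its fixed spaces are
\begin{equation}
V_m=\C e_1\oplus\R v_m\quad(0\leq m\leq q-2),\qquad V_{q-1}=\C e_1\;,
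\end{equation}
with non-zero vectors $v_m\in\{0\}\times\C^{n-1}$. We set $\Sigma_m:=S\cap V_m$.

\emph{The perturbation.} We regard $f$ from Lemma \ref{lem:function} as a function on $P(\C\oplus\R)$, with $\RP^1=P(\C)$. Let $b$ be a function supported near $p_1$ with $db(p_1)=0$ and $b|_{\RP^1}=x^2$ near $p_1$. Let $\ell:\C^{n-1}\to\R$ be real linear with $\ell(v_m)\neq0$ for all $m$. We choose a smooth family of even functions $F^s$ on $S$ such that
\begin{equation}
F^s(z)=(f+sb)\big([z_1:\ell(z')]\big)\qquad\text{near }\Sigma_0\cup\cdots\cup\Sigma_{q-1}\;.
\end{equation}
We denote the lifts of $p_k$ to the circle $\Sigma_{q-1}$ by $\pm p_k$. They are critical points of $F^s:S\to\R$, and the critical values $c_k$ do not depend on $s$.

Let $\kappa_\tau$, for $\tau$ near $0$, be an isotopy of $S$ which starts at the identity, commutes with $-1$, and satisfies $\kappa_\tau(p_k)=\varphi^{c_k\tau}(p_k)$. Let $G^s_\tau$ be the $2$-homogeneous extension of $F^s\circ\kappa_\tau^{-1}$, and let $\rho^s_\tau$ be the flow of this time-dependent Hamiltonian. At the point $\kappa_\tau(p_k)$ we have $dG^s_\tau=c_k\,dH$. Therefore
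\begin{equation}\label{eqn:exact}
\rho^s_\eps(\pm p_k)=\varphi^{c_k\eps}(\pm p_k)\;.
\end{equation}
We will show that $\psi:=A\circ\rho_\eps^s$ has exactly three translated points for small $\eps\neq0$ and suitable $s$. They are given by the zeros of
\begin{equation}
\mathcal{E}_{\eps,s}:S\times\R/2\pi\Z\longrightarrow\C^n,\qquad(z,t)\mapsto\varphi^{-t}A\rho_\eps^s(z)-z\;.
\end{equation}
By \eqref{eqn:exact} the points $(\pm p_k,t_m+c_k\eps)$ are zeros. We have to exclude all others.

\emph{Reduction to $\Sigma_m$.} The map $\mathcal{E}_0:=\mathcal{E}_{0,s}$ does not depend on $s$. Its zero set is the disjoint union of the manifolds $\Sigma_m\times\{t_m\}$. With $A_m:=\varphi^{-t_m}A$ the differential at $(z,t_m)$ is
\begin{equation}
d\mathcal{E}_0(\hat z,\hat t)=(A_m-1)\hat z-\hat t\,X_H(z),\qquad\hat z\in T_zS\;.
\end{equation}
Since $z\in V_m$ is transverse to $S$, the space $(A_m-1)T_zS$ is the whole image of $A_m-1$, which is the $\om$-complement of $V_m$. Hence the image of $d\mathcal{E}_0$ is the $\om$-complement of $V_m\cap\ker dH(z)=T_z\Sigma_m$. It follows that $\ker d\mathcal{E}_0=T_z\Sigma_m$ and that $\om$ identifies the cokernel with $T_z^*\Sigma_m$. For $\hat z\in T_z\Sigma_m$ we compute
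\begin{equation}
\om\big(\hat z,\p_\eps\mathcal{E}_{\eps,s}(z,t_m)|_{\eps=0}\big)=\om\big(\hat z,A_mX_{G^s_0}(z)\big)=\om\big(\hat z,X_{G^s_0}(z)\big)=dF^s(\hat z)\;.
\end{equation}

We now perform the Lyapunov-Schmidt reduction. Choose a small tubular neighborhood of $\Sigma_m\times\{t_m\}$ whose projection $\pi_m$ to $\Sigma_m$ does not depend on $t$. On each fiber we solve the component of $\mathcal{E}_{\eps,s}=0$ along the image of $d\mathcal{E}_0$ by the implicit function theorem, and we divide the remaining component by $\eps$. This gives a smooth family of $1$-forms $\beta^m_{\eps,s}$ on $\Sigma_m$ with
\begin{equation}
\beta^m_{0,s}=d\big(F^s|_{\Sigma_m}\big)\;.
\end{equation}
For small $s$ and small $\eps\neq0$ the projection $\pi_m$ maps the zeros of $\mathcal{E}_{\eps,s}$ in the tubular neighborhood bijectively onto the zeros of $\beta^m_{\eps,s}$. By compactness there are no zeros outside these neighborhoods. By \eqref{eqn:exact} every $\beta^m_{\eps,s}$ vanishes at the six points $\pm p_k$.

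If $m\leq q-2$, then $F^0|_{\Sigma_m}$ is the lift of $f$ to the $2$-sphere. So $\beta^m_{0,0}$ has exactly six zeros, all transverse. For small $(\eps,s)$ the form $\beta^m_{\eps,s}$ therefore vanishes only at the points $\pm p_k$.

On the circle $\Sigma_{q-1}$ the same argument applies away from $\pm p_1$. Near $p_1$ the form vanishes at $x=0$, so we can write
\begin{equation}
\beta^{q-1}_{\eps,s}=x\,h(x,\eps,s)\,dx,\qquad h(x,0,s)=3x+2s\;,
\end{equation}
with $h$ smooth. By the implicit function theorem there is $s(\eps)$ with $s(0)=0$ and $h(0,\eps,s(\eps))=0$. Since $\p_xh>0$, for this choice of $s$ the point $x=0$ is the only zero in a fixed neighborhood of $p_1$. The zero set of $\mathcal{E}_{\eps,s}$ is $\Z/2$-invariant, so the same holds near $-p_1$.

Hence for small $\eps\neq0$ and $s=s(\eps)$ the translated points of $\psi$ are exactly $\pm p_0$, $\pm p_1$, and $\pm p_2$. This completes the proof of Theorem \ref{thm:main}. \qed

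\end{document}
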